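\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\rms}{\operatorname{rms}}
\newcommand{\avg}{\operatorname{avg}}

\title{A nonlocal Swift--Hohenberg model emerges from the Boussinesq dynamics in wide thin layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Convection in a wide layer forms patterns whose rolls point in every direction. The standard model of such patterns is the Swift--Hohenberg equation, but its derivation from the fluid equations has remained formal, because a whole circle of wavevectors loses stability at once. This article justifies the model, with its nonlocal cubic term, for three dimensional Rayleigh--B\'enard convection between rigid plates at every Prandtl number. Let $\eps^2$ be the linear growth rate, and let the layer be periodic with any width $L\le\exp(c\eps^{-1/18})$. Then all small initial data give global smooth solutions. After a transient, each solution is tracked on every time interval of length $\eps^{-2}$ by a solution of the model. The local root-mean-square error is $O(\eps^{3/2}\log^2(L/\eps))$, against a pattern amplitude of order~$\eps$. Conversely, every model solution of the natural size is realised by the fluid. No assumption is made on the planform or its defects. It follows that, in the mean, convection near onset is frozen on its natural time scale.
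\end{abstract}

\tableofcontents

\section{Introduction}

A layer of fluid heated from below is the classic example of a system that is thin in one direction and wide in the others. Just above onset it forms rolls, targets, grain boundaries and dislocations. \citet{SH77} proposed to describe them all by one scalar field on the plane. Formal reductions of the Boussinesq equations produce a nonlocal cubic term, and a Lyapunov functional at leading order \citep{SLB65,Cross80,Roberts92}. Accordingly, \citet{Roberts94} argued that the right model has the form
\begin{equation}\label{eq:sh}
\partial_t\phi=\eps^2\phi-d(1+\Delta)^2\phi-\phi\,M(D)\phi^2,
\end{equation}
where $M(D)$ is a radially symmetric convolution. These derivations give no error bounds, and later ones are also formal \citep{MaSpiegel11}. This article proves that \eqref{eq:sh} emerges from the fluid equations, and bounds its error.

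Rigorous theory is well developed for one long direction. There the Ginzburg--Landau equation approximates the microscale dynamics \citep{CE90,Schneider94a}, attracts small solutions \citep{Eckhaus93}, and yields global existence \citep{Schneider94b,MS95,Schneider99}. \citet{KT18} and \citet{BS26} treat nonlocal and quasilinear systems. \citet{Roberts13} sought the existence, emergence and error of macroscale models in long thin domains from a local analysis, and listed Turing patterns in several slow directions as a problem for the future. Existing extensions to the plane expand about finitely many critical modes \citep[e.g.][]{Schneider95,RB17}. Bifurcation theory applies when the period is fixed and $\eps$ is then taken small \citep[e.g.][]{MaWang06}. I know of no earlier justification of a model that retains the whole critical circle for arbitrary patterns.

Three obstacles arise. First, the circle supports no finite list of amplitudes. Second, the available bound on the peak amplitude is $\eps^{1/2}$, not~$\eps$, so the usual estimate of the cubic term fails over times~$\eps^{-2}$. Third, pressure drives a mean flow that couples distant parts of the layer \citep{SZ81}.

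The approach here measures fields in mean square over discs of radius~$1/\eps$. In this norm the cubic term splits into a monotone part, a small remainder, and a part that only couples rolls crossing at a nonzero angle. The last part obeys an analogue of Ladyzhenskaya's inequality. The mean flow costs only powers of $\log L$. I borrow the mode filter, and the idea of proving global existence by a chain of approximations, from \citet{Schneider94a,Schneider94b}, and the weighted energy method from \citet{MS95}.

Section~\ref{sec:model} constructs the model and states the main result, Theorem~\ref{thm:main}. Section~\ref{sec:sh} analyses the model alone. Section~\ref{sec:reduce} shows that convection solves a weakly forced version of it, and Section~\ref{sec:emerge} combines the two. The appendices prove the two linear lemmas, so the theorem rests on no unverified spectral hypothesis.

\section{A scalar PDE models convection}\label{sec:model}

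Let $x\in\RR^2$ be horizontal and $y\in I=(-y_0,y_0)$ be vertical. The symbols $\nabla$ and $\Delta$ act in $x$ only, whereas $\nabla_3$ and $\Delta_3$ act in $(x,y)$. Write the velocity as $u=(v,w)$, with $v$ horizontal. With a symmetric scaling of the temperature deviation~$\theta$, the Boussinesq equations are
\begin{equation}\label{eq:rb}
\begin{aligned}
\partial_tu+(u\cdot\nabla_3)u+\nabla_3p&=\nu\Delta_3u+R\theta e_y,\qquad\nabla_3\cdot u=0,\\
\partial_t\theta+u\cdot\nabla_3\theta&=\Delta_3\theta+Rw.
\end{aligned}
\end{equation}
The field $U=(v,w,\theta)$ vanishes on the plates $y=\pm y_0$. Both $U$ and $p$ are $L$-periodic in $x_1$ and~$x_2$. The Prandtl number $\nu>0$ is fixed, and the Rayleigh number is $\Ra=R^2(2y_0)^4/\nu$. Abbreviate \eqref{eq:rb} as
\[
\partial_tU=\cL U-\PP B(U,U),\qquad B(U,\tilde U):=(u\cdot\nabla_3)\tilde U,
\]
where $\PP$ is the Leray projection. The operator $\cL$ is self-adjoint, and acts as $\cL(k)$ on the Fourier mode~$e^{ik\cdot x}$. The multiplier with symbol $m(k)$ is denoted $m(D)$.

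Say that a field has \emph{type}~$-$ if $v$ is odd in~$y$ and $w,\theta$ are even. It has \emph{type}~$+$ if the parities are opposite. The two types are orthogonal, and $\cL$ preserves each. If $U$ and $\tilde U$ have type~$-$, then $B(U,\tilde U)$ has type~$+$.

\subsection{A circle of modes is critical}

\begin{lemma}[critical circle]\label{lem:circle}
There are $R_c>0$ and a unit of length with the following property. At $R=R_c$ every eigenvalue of every $\cL(k)$ is negative, except for a simple zero eigenvalue when $|k|=1$. Its eigenvector has type~$-$. Near $|k|=1$ this eigenvalue is $-d(1-|k|^2)^2+O(|1-|k|^2|^3)$ with $d>0$.
\end{lemma}

These facts are classical numerically \citep{Chandra61}, and simplicity is due to \citet{Yudovich66}. Appendix~\ref{app:circle} proves the lemma.

Adopt this unit of length, and set $\Lambda:=1+\Delta$, with symbol $\Lambda(k)=1-|k|^2$. For $(|k|,R)$ near $(1,R_c)$, let $\lambda(k)$ be the critical eigenvalue, with unit eigenvector
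\[
\Phi(k)=(ikW_k'/|k|^2,\ W_k,\ \Theta_k).
\]
The real profiles $W_k(y),\Theta_k(y)$ are analytic in $|k|^2$ and~$R$. At $(1,R_c)$ denote them by $W,\Theta$, so that
\begin{equation}\label{eq:eig}
\nu(\partial_y^2-1)^2W=R_c\Theta,\qquad(\partial_y^2-1)\Theta+R_cW=0.
\end{equation}
There $\partial_R\lambda=2\int W\Theta\,dy>0$. For $R>R_c$ define $\eps^2$ to be the value of $\lambda$ on $|k|=1$. Then $R-R_c$ is comparable to~$\eps^2$, and
\begin{equation}\label{eq:disp}
\lambda=\eps^2-d\Lambda^2+a_1\Lambda^3+\eps^2a_2\Lambda
\end{equation}
with $a_1,a_2$ smooth, uniformly in~$\eps$. A scalar pattern $\psi(x)$ represents the fluid field
\[
\cV\psi:=(W'\nabla\psi,\ W\psi,\ \Theta\psi).
\]

\subsection{Slaved modes determine the kernel}

Put $s=|k|^2$ and $\beta=1-s/2$. Since $|\nabla\psi|^2=(1+\frac12\Delta)\psi^2-\psi\Lambda\psi$, direct substitution gives
\begin{equation}\label{eq:source}
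B(\cV\psi,\cV\psi)=b(D)\psi^2-b_*(D)(\psi\Lambda\psi).
\end{equation}
Here $b_*=(\frac12ikW'^2,WW',W'\Theta)$ and $b=(ikb_1,b_2,b_3)$, where
\[
b_1=\tfrac12(\beta W'^2+WW''),\qquad b_2=(\beta+1)WW',\qquad b_3=\beta W'\Theta+W\Theta'.
\]
The horizontal part of $b$ is a gradient, so this source drives no mean flow.

Let $\cL_c$ denote $\cL$ at $R=R_c$. The type~$+$ solution of $\cL_c(k)h=\PP b$ is $h(k)=(ikX',sX,H)$, where the odd functions $X,H$ solve
\begin{equation}\label{eq:h}
-\nu(\partial_y^2-s)^2X+R_cH=b_2-b_1',\qquad(\partial_y^2-s)H+R_csX=b_3,
\end{equation}
with $X=X'=H=0$ on the plates. This problem is uniquely solvable for $s>0$ by Lemma~\ref{lem:circle}, and at $s=0$ because it is then triangular. Hence $X$ and $H$ are analytic in $s\ge0$. Define
\begin{equation}\label{eq:M}
M(k):=-\langle h(k),b(k)\rangle_{L^2(I)}.
\end{equation}

\begin{lemma}[the kernel]\label{lem:kernel}
The function $M$ is analytic in $|k|^2$, and positive for $|k|\le2$. For $k=k'+q$, let $n(k,k')$ be the inner product of $\Phi(k)$ with the coefficient of $e^{ik\cdot x}$ in
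\[
B\big(\cV e^{ik'\cdot x},h(q)e^{iq\cdot x}\big)+B\big(h(q)e^{iq\cdot x},\cV e^{ik'\cdot x}\big).
\]
Then for $|k|,|k'|$ near one, and with uniformly smooth functions~$n_j$,
\begin{equation}\label{eq:n}
n=M(q)+\Lambda(k)n_1+\Lambda(k')n_2+\eps^2n_3.
\end{equation}
\end{lemma}

\begin{proof}
We have $M=-\langle h,\cL_ch\rangle\ge0$. Equality forces $h=0$, and then $b_3\equiv0$ by~\eqref{eq:h}. Suppose this occurs for some $s\le4$, so that $\beta\ge-1$. The profiles are analytic and vanish on the plates. Integrating $b_3=0$ near a plate therefore gives $\beta<0$ and $|W|=C|\Theta|^m$ with $m=-1/\beta\ge1$. Thus $|\Theta''|\le C|\Theta|$ there, by~\eqref{eq:eig}, so $\Theta'\ne0$ at the plate. As $W'=0$ at the plate, $m$ is an integer with $m\ge2$. Now
\[
\Theta''=\Theta-C'\Theta^m,\qquad\Theta'^2=C''+\Theta^2-\tfrac{2C'}{m+1}\Theta^{m+1},\qquad C'\neq0.
\]
Consequently $\partial_y^2$ raises the degree of any nonconstant polynomial in $\Theta$ by exactly $m-1$. So $(\partial_y^2-1)^2W$ has degree $3m-2\ge4$ in~$\Theta$, which contradicts~\eqref{eq:eig}.

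The function $n$ involves the wavevectors only through their inner products. It is therefore analytic in $|k|^2$, $|k'|^2$, $|q|^2$ and~$R$. To obtain \eqref{eq:n} it suffices to show that $n=M(q)$ when $R=R_c$ and $|k|=|k'|=1$.

For three plane waves whose wavevectors sum to zero, set $T(U_1,U_2,U_3)=\int B(U_1,U_2)\cdot U_3\,dy$. This is antisymmetric in $U_2,U_3$. In an obvious notation,
\[
n=T(\Phi_{k'},h_q,\Phi_{-k})+T(h_q,\Phi_{k'},\Phi_{-k}).
\]
A reflection of the plane fixes $q$ and exchanges $k'$ with~$-k$. So the second term equals its own negative, and vanishes. The first term equals $-T(\Phi_{k'},\Phi_{-k},h_q)$, which the reflection shows to be symmetric in its first two entries. Polarising \eqref{eq:source} identifies it as $-\int b(-q)\cdot h(q)\,dy=M(q)$.
\end{proof}

Keep \eqref{eq:M} on a neighbourhood of the disc $|k|\le2$. Extend it to any smooth, radial, positive symbol that is constant outside a compact set. This completes the definition of the model~\eqref{eq:sh}.

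Fix also a smooth radial cut-off $\chi(k)\in[0,1]$ that equals one near $|k|=1$. Its support is an annulus in $|k|<3/2$, chosen so thin that $\lambda$ is simple, isolated and at most $C\eps^2-c\Lambda^2$ there, and that sums of two of its wavevectors lie in the neighbourhood just mentioned. The \emph{order parameter} of the fluid is the real field
\[
\psi:=\chi(D)\langle\Phi(D),U\rangle_{L^2(I)}.
\]

\subsection{The model is emergent and accurate}

Let $[U](x)$ be the $H^1$ norm of $U$ on the cell $\{|x'-x|<1\}\times I$. Define the largest local root-mean-square
\[
\rms U:=\eps\sup_{x_0}\Big(\int_{|x-x_0|<1/\eps}[U]^2\,dx\Big)^{1/2}.
\]
Steady rolls have $\rms U$ of order~$\eps$. The norm $\|\cdot\|_*$ in the last part of the theorem is defined by~\eqref{eq:star} with $\mu=\eps$. Rolls have $\|\phi\|_*$ of order one, and Lemma~\ref{lem:diss} shows that a fixed ball in this norm is absorbing for the model.

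\begin{theorem}[existence, emergence and accuracy]\label{thm:main}
For each $\nu>0$ there are $c,C>0$ as follows. Let $L\ge2$ and $0<\eps\le\mu_0\le c(\log L)^{-18}$. Let $U_0$ be periodic, have divergence-free velocity, vanish on the plates, and satisfy $\|U_0\|_{C^2}\le\mu_0^3$.
\begin{enumerate}
\item The solution of~\eqref{eq:rb} with data $U_0$ exists and is smooth for all $t>0$.
\item For all $t\ge2\eps^{-2}$,
\[
\sup_x[U]\le C\eps^{1/2},\qquad\rms U\le C\eps,\qquad\rms(U-\cV\psi)\le C\eps^2.
\]
\item For every $t_0\ge2\eps^{-2}$, the solution $\phi$ of~\eqref{eq:sh} with $\phi(t_0)=\psi(t_0)$ satisfies
\begin{equation}\label{eq:error}
\rms(U-\cV\phi)\le C\eps^{3/2}\log^2(L/\eps)\,e^{C\eps^2(t-t_0)}\quad\text{for all }t\ge t_0.
\end{equation}
\item Conversely, let $\phi$ be any smooth $L$-periodic solution of~\eqref{eq:sh} with $\|\phi(0)\|_*\le K$. Then some global smooth solution of~\eqref{eq:rb} satisfies~\eqref{eq:error} with $t_0=0$. In this part $c$ and $C$ also depend on~$K$.
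\end{enumerate}
\end{theorem}

\section{The model is dissipative and stable}\label{sec:sh}

The fluid starts at an amplitude that may be far above~$\eps$. We therefore work at a variable scale $\mu\ge\eps$, assumed small, and put $\ell:=\log(L/\mu)$. The notation $A\lesssim A'$ means $A\le CA'$, where $C$ is independent of $L$, $\eps$ and~$\mu$. Within the proof of a statement that involves a bound~$K$, the constant may depend on~$K$ unless we say otherwise.

\subsection{Measure fields on large discs}

For functions on $\RR^2$ define
\begin{equation}\label{eq:star}
\|f\|_p:=\sup_{x_0}\|f\|_{L^p(|x-x_0|<1/\mu)},\qquad
\|f\|_*:=\|f\|_2+\mu^{-1}\|\Lambda f\|_2+\mu^{-1/2}\|f\|_4.
\end{equation}
Norms over the whole plane are written $\|\cdot\|_{L^p}$. The norms $\|\cdot\|_p$ obey H\"older's inequality, and convolution with a finite measure is bounded in each. So multilinear multipliers with smooth compactly supported symbols also obey H\"older's inequality. Call a function \emph{band-limited} if its spectrum lies in $|k|\le5$.

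\paragraph{Multipliers}
For a smooth symbol~$m$,
\begin{equation}\label{eq:mult}
\|m(D)f\|_2\lesssim\max_{|\alpha|\le3}\mu^{|\alpha|}\|\partial^\alpha m\|_{L^\infty}\|f\|_2,\qquad
\|m(D)f\|_2\lesssim\max_{|\alpha|\le3}\mu^{|\alpha|}\|\partial^\alpha m\|_{L^2}\|f\|_1.
\end{equation}
To see this, cut the kernel smoothly into shells $|x|\sim2^j/\mu$. Three integrations by parts bound the symbol of the $j$th piece by $8^{-j}$ times the stated maximum. That piece couples each disc to only $O(4^j)$ others, so Plancherel's theorem and summation in $j$ give~\eqref{eq:mult}. In particular, for $0<t\le\mu^{-2}$,
\begin{equation}\label{eq:heat}
\begin{aligned}
\|\Lambda e^{-dt\Lambda^2}f\|_2&\lesssim\min\{t^{-1/2}\|f\|_2,\ t^{-3/4}\|f\|_1\},\\
\|\Lambda^2e^{-dt\Lambda^2}f\|_2&\lesssim(1+t)^{-1}\|f\|_2\quad\text{for band-limited }f.
\end{aligned}
\end{equation}
By \eqref{eq:disp}, the second bound also holds for $e^{t\lambda(D)}$ when the spectrum of $f$ lies in the support of~$\chi$.

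\paragraph{Weights}
Let $\rho=(1+\mu^2|x-x_0|^2)^{-3/2}$ and $|f|_\rho:=\|\rho f\|_{L^2}$. Then $\sup_{x_0}|f|_\rho$ is comparable to $\|f\|_2$, and $\int\rho|f|\lesssim\|f\|_1$. We have $|\nabla^j\rho|\lesssim\mu^j\rho$, and integration by parts gives $|\nabla f|_\rho\lesssim|f|_\rho+|\Lambda f|_\rho$. The kernel of $M(D)$ is a multiple of the Dirac mass plus a Schwartz function. Hence
\begin{equation}\label{eq:comm}
\|\Lambda(\rho f)-\rho\Lambda f\|_{L^2}\lesssim\mu(|f|_\rho+|\Lambda f|_\rho),\qquad
\|M(D)(\rho f)-\rho M(D)f\|_{L^2}\lesssim\mu|f|_\rho,
\end{equation}
and similarly for other symbols of the same kind as~$M$.

\paragraph{Peak values}
For $0<\delta\le1$ set
\[
N_\delta(f)^2:=\delta\|f\|_{L^2}^2+\delta^{-1}\|\Lambda f\|_{L^2}^2,\qquad P_\delta(a):=\frac{\delta}{\delta^2+a^2}.
\]
Since $\int P_\delta(\Lambda(k))\,dk\le\pi^2$, Cauchy--Schwarz gives $\|f\|_{L^\infty}\lesssim N_\delta(f)$. Applied to $\rho f$, this yields
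\begin{equation}\label{eq:agmon}
\|f\|_\infty\lesssim\delta^{1/2}\|f\|_2+\delta^{-1/2}\|\Lambda f\|_2\quad(\mu\le\delta\le1),\qquad
\|f\|_\infty\lesssim\mu^{1/2}\|f\|_*.
\end{equation}

\subsection{Solutions enter a fixed ball}

\begin{lemma}[dissipation]\label{lem:diss}
There is a constant $K_0$, and for each $K$ a constant $\bar K(K)$, such that the following holds when $\mu$ is small enough in terms of~$K$. Every smooth periodic solution of~\eqref{eq:sh} with $\|\phi(0)\|_*\le K$ is global and satisfies $\|\phi(t)\|_*\le\bar K(K)$ for $t\ge0$. Moreover $\|\phi(t)\|_*\le K_0$ for $t\ge\mu^{-2}$.
\end{lemma}

\begin{proof}
In this proof the implied constants do not depend on~$K$. Define
\[
Y:=|\phi|_\rho^2,\qquad E:=\tfrac d2|\Lambda\phi|_\rho^2+\tfrac14\langle\rho\phi^2,M(D)(\rho\phi^2)\rangle.
\]
As $M$ is bounded above and below, $E$ is comparable to $|\Lambda\phi|_\rho^2+|\phi^2|_\rho^2$. Multiply \eqref{eq:sh} by $\rho^2\phi$, integrate, and use~\eqref{eq:comm} to get $Y'+cE\lesssim\mu^2Y$. Also $Y^2\le|\phi^2|_\rho^2\int\rho^2\lesssim\mu^{-2}E$. Therefore $Y'+cE+c\mu^2Y^2\lesssim\mu^2$, with a smaller~$c$, and
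\begin{equation}\label{eq:Y}
Y(t)\lesssim1+\min\{Y(0),(\mu^2t)^{-1}\},\qquad\int_t^{t+\mu^{-2}}E\,dt'\lesssim1+Y(t).
\end{equation}

Next suppose that $\|\phi\|_\infty\le1$. Differentiate $E$, move the derivatives off~$\phi_t$, and commute the weight:
\[
E'=\int\rho^2\phi_t(\eps^2\phi-\phi_t)\,dx+O(\mu)\,|\phi_t|_\rho\big(|\Lambda\phi|_\rho+|\Lambda^2\phi|_\rho+|\phi^2|_\rho\big).
\]
The equation gives $|\Lambda^2\phi|_\rho\lesssim|\phi_t|_\rho+\mu^2|\phi|_\rho+|\phi^2|_\rho$. Hence $E'\lesssim\mu^2E+\mu^4Y$.

For $t\le\mu^{-2}$, Gronwall's inequality gives $E\le C(K)\mu^2$. For $t\ge\mu^{-2}$, the bounds \eqref{eq:Y} show that $Y\lesssim1$ on $[t-\frac12\mu^{-2},t]$ and that $E\lesssim\mu^2$ at some time in this interval. Thus $E(t)\lesssim\mu^2$. Taking suprema over $x_0$ gives both bounds on $\|\phi\|_*$. By \eqref{eq:agmon} they imply $\|\phi\|_\infty\le C(K)\mu^{1/2}<1$. So the supposition persists, and the solution is global.
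\end{proof}

\subsection{Crossing rolls interact weakly}

Two circles of radius one meet transversally unless their centres are at distance zero or two. The next lemma turns this fact into an estimate. It is a variant of the classical computation of the convolution of arc length with itself \citep[cf.][]{Fefferman70}.

\begin{lemma}[bilinear estimate]\label{lem:bilinear}
Let $M_1$ be a bounded smooth radial symbol that vanishes at $|q|=0$ and $|q|=2$. For all $\delta_j\in(0,1]$,
\[
\big|\langle f_1f_2,M_1(D)(f_3f_4)\rangle\big|\lesssim\prod_{j=1}^4N_{\delta_j}(f_j).
\]
\end{lemma}

\begin{proof}
It suffices to bound $\int|M_1|\,|\widehat{f_1f_2}|^2dq$ by $N_{\delta_1}(f_1)^2N_{\delta_2}(f_2)^2$. By Cauchy--Schwarz in the convolution, this follows once $|M_1(q)|J(q)$ is uniformly bounded, where
\[
J(q):=\int P_{\delta_1}(1-|k|^2)\,P_{\delta_2}(1-|q-k|^2)\,dk.
\]
Use polar coordinates with $a=|k|^2$. The function $P_{\delta_2}$ is the modulus of the imaginary part of $1/(\cdot+i\delta_2)$, and $\int_0^{2\pi}(\zeta+A\cos\vartheta)^{-1}d\vartheta=2\pi(\zeta^2-A^2)^{-1/2}$. So the angular integral is at most
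\[
2\pi\big|(1-a-|q|^2)^2-4a|q|^2\big|^{-1/2}=2\pi|(a-a_+)(a-a_-)|^{-1/2},\qquad a_\pm=(1\pm|q|)^2.
\]
Since $a_+-a_-=4|q|$, this is $\lesssim|q|^{-1/2}\sum_\pm|a-a_\pm|^{-1/2}$. Further,
\[
\int P_{\delta_1}(1-a)|a-a_\pm|^{-1/2}da\lesssim|1-a_\pm|^{-1/2},\qquad|1-a_\pm|=|q|\,\big|2\pm|q|\big|.
\]
Hence $J(q)\lesssim|q|^{-1}\big|2-|q|\big|^{-1/2}$, and the zeros of $M_1$ cancel both singularities.
\end{proof}

\subsection{Forcing causes only small errors}

\begin{definition}\label{def:approx}
A periodic function $f(x,t)$, smooth in $x$ and $C^1$ in~$t$, is a \emph{$K$-approximate solution} if $\|f\|_*\le K$ and
\begin{equation}\label{eq:forced}
\partial_tf=\eps^2f-d\Lambda^2f-fM(D)f^2+\Lambda G+F,
\end{equation}
where $G$ is band-limited, $\|G\|_2\le K\ell^2\mu^{3/2}$ and $\|F\|_1\le K\ell^2\mu^2$.
\end{definition}

\begin{proposition}[stability]\label{prop:stable}
Let $\mu$ be small enough in terms of~$K$. The difference $r=f-\tilde f$ of two $K$-approximate solutions satisfies
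\begin{equation}\label{eq:stable}
\|r(t)\|_2\lesssim e^{C\mu^2t}\big(\|r(0)\|_2+\ell^2\mu^{1/2}\big).
\end{equation}
If $r(0)=0$, then also $\|r(t)\|_*\lesssim\ell^3\mu^{1/6}$ for $0\le t\le\mu^{-2}$.
\end{proposition}

\begin{proof}
\emph{Split the cubic term.}
Regard $M$ as a function of~$|q|$, and put
\[
M_0=\tfrac13\big(2M(0)+M(2)\big)>0,\qquad\kappa=\tfrac1{12}\big(M(0)-M(2)\big).
\]
Let $\omega$ be a smooth, radial, compactly supported symbol equal to $\kappa(4-3|q|^2)$ on $|q|\le3$. Then $M_1:=M-M_0-\omega$ vanishes at $|q|=0$ and $|q|=2$.

The $\omega$-term is only a forcing. Indeed, let $f_1=\chi(D)f$. As $(1-\chi)/\Lambda$ has an integrable kernel, $\|f-f_1\|_2\lesssim\|\Lambda f\|_2\lesssim\mu$. Hence
\[
\|f\omega(D)f^2-f_1\omega(D)f_1^2\|_1\lesssim\|f\|_4^2\|f-f_1\|_2\lesssim\mu^2.
\]
The product rule gives the identity
\[
f_1\omega(D)f_1^2=\kappa f_1(4+3\Delta)f_1^2=\kappa\Lambda(f_1^3)+3\kappa f_1^2\Lambda f_1.
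\]
Here $\|f_1^3\|_2\lesssim\mu^{3/2}$ and $\|f_1^2\Lambda f_1\|_1\lesssim\mu^2$. So we may replace $M$ by $M_0+M_1$ in~\eqref{eq:forced}, for both $f$ and~$\tilde f$. From now on $G$ and $F$ denote the differences of the resulting forcings.

\emph{Estimate the energy of the difference.}
Put $z=\rho r$. Multiply the equation for $r$ by $\rho^2r$ and integrate. By~\eqref{eq:comm}, the linear terms contribute at most $-\frac d2\|\Lambda z\|_{L^2}^2+C\mu^2\|z\|_{L^2}^2$. The $M_0$-term has a good sign, since $(f^3-\tilde f^3)r\ge0$.

For the $M_1$-term write
\[
fM_1(D)f^2-\tilde fM_1(D)\tilde f^2=rM_1(D)f^2+\tilde fM_1(D)\big((f+\tilde f)r\big).
\]
Commuting $\rho$ with $M_1(D)$ costs $O(\mu^2)\|z\|_{L^2}^2$, because $\|f\|_\infty^2+\|\tilde f\|_\infty^2\lesssim\mu$. What remains is a sum of forms $\langle f_1f_2,M_1(D)(f_3f_4)\rangle$, in which two factors equal $z$ and the other two are $f$ or~$\tilde f$.

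To localise these forms, take a smooth compactly supported $\eta$ with $\int\eta^4=1$, and let $\eta_\xi(x)=\eta(\mu(x-\xi))$. Then $\mu^2\int\eta_\xi(x)^2\eta_\xi(x')^2d\xi=1+O(\mu|x-x'|)$. So each form equals
\[
\mu^2\int\big\langle\eta_\xi f_1\,\eta_\xi f_2,\ M_1(D)(\eta_\xi f_3\,\eta_\xi f_4)\big\rangle\,d\xi+O(\mu^2)\|z\|_{L^2}^2.
\]
We have $N_\mu(\eta_\xi f)^2+N_\mu(\eta_\xi\tilde f)^2\lesssim\mu$. For $\mu\le\delta\le1$ we also have $\mu^2\int N_\delta(\eta_\xi z)^2d\xi\lesssim N_\delta(z)^2$. Lemma~\ref{lem:bilinear} thus bounds each form by a constant times
\[
\mu\delta\|z\|_{L^2}^2+\mu\delta^{-1}\|\Lambda z\|_{L^2}^2.
\]
Choose $\delta$ to be a large multiple of~$\mu$. The dissipation then absorbs the second term.

Finally, using $\|z\|_{L^\infty}\lesssim N_\mu(z)$, the forcing contributes at most a constant times
\[
\big(\|G\|_2+\mu^{-1/2}\|F\|_1\big)\big(\|\Lambda z\|_{L^2}+\mu\|z\|_{L^2}\big).
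\]
Altogether $\frac{d}{dt}\|z\|_{L^2}^2\lesssim\mu^2\|z\|_{L^2}^2+\ell^4\mu^3$. Gronwall's inequality and a supremum over $x_0$ give~\eqref{eq:stable}.

\emph{Improve the norm.}
Suppose $r(0)=0$. Let $A_0$ and $A_1$ be the suprema of $\|r\|_2$ and $\|\Lambda r\|_2$ up to any given time not exceeding~$\mu^{-2}$. Then $A_0\lesssim\ell^2\mu^{1/2}$. The difference of the cubic terms has $\|\cdot\|_2$ norm $\lesssim\mu\|r\|_\infty$.

Apply Duhamel's formula for $e^{-dt\Lambda^2}$ over the preceding time $\delta^{-2}$, or from time zero if that is shorter. By \eqref{eq:heat} and~\eqref{eq:agmon},
\[
A_1\lesssim\delta A_0+\delta^{-1}\mu\big(\delta^{1/2}A_0+\delta^{-1/2}A_1\big)+\ell^3\mu^{3/2}+\delta^{-1/2}\ell^2\mu^2.
\]
Now take $\delta$ to be a large multiple of $\mu^{2/3}$, so that the $A_1$ on the right is absorbed. This gives $A_1\lesssim\ell^3\mu^{7/6}$, and then $\|r\|_\infty\lesssim\ell^3\mu^{5/6}$. Hence $\|r\|_4^2\le\|r\|_2\|r\|_\infty\lesssim\ell^5\mu^{4/3}$. These three bounds give $\|r\|_*\lesssim\ell^3\mu^{1/6}$.
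\end{proof}

\section{Convection solves a forced model}\label{sec:reduce}

For a fluid field put $\|U\|_p:=\|[U]\|_p$. For a source term $Z$, let $[Z]^-(x)$ be its $L^{3/2}$ norm on the same cell, and put $\|Z\|_p^-:=\|[Z]^-\|_p$. Sobolev's inequality gives
\[
[B(U,\tilde U)]^-\lesssim[U]\,[\tilde U].
\]
Each cell norm at $x$ is bounded by a constant times its own integral over $|x'-x|<2$. Hence $\|U\|_q\lesssim\|U\|_p$ whenever $p\le q$. On band-limited scalars, the maps $\cV$, $\Phi(D)\chi(D)$ and $h(D)$ are bounded in every~$\|\cdot\|_p$. The map $Z\mapsto\chi(D)\langle\Phi(D),Z\rangle$ is bounded from $\|\cdot\|_p^-$ to~$\|\cdot\|_p$.

\subsection{Fast modes decay despite the pressure}

Let $\Pi(k)$ be the orthogonal projection onto $\Phi(k)$, and define
\[
S(t):=e^{t\cL}\PP\big(1-\chi(D)\Pi(D)\big).
\]
The symbol of $S(t)$ is discontinuous at $k=0$, where the pressure acts on the mean flow as a Riesz transform. This is the only place where the width $L$ enters the analysis.

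\begin{lemma}[fast decay]\label{lem:fast}
For small $\eps$, for $1\le p\le\infty$ and for periodic~$Z$,
\[
\|S(t)Z\|_p\lesssim\ell^2t^{-3/4}e^{-ct}\|Z\|_p^-.
\]
\end{lemma}

Appendix~\ref{app:fast} gives the proof.

\subsection{Project onto the order parameter}

Subtract the slaved modes by setting $V:=U-h(D)\psi^2$ and $g:=(1-\chi\Pi)V$. Since $h$ has type~$+$,
\begin{equation}\label{eq:split}
U=\Phi(D)\psi+h(D)\psi^2+g.
\end{equation}

\begin{definition}
At scale $\mu$, a solution is \emph{$K$-tame} at a given time if $\|\psi\|_*\le K$ and $\|g\|_{4/3}\le K\mu$. It is \emph{$K$-prepared} at time $\tau$ if
\[
\|\Lambda^2\psi(\tau)\|_2\le K\mu^{3/2},\qquad\sup_{t\ge0}\|S(t)V(\tau)\|_{4/3}\le K\ell^2\mu^{3/2}.
\]
\end{definition}

\begin{proposition}[reduction]\label{prop:reduce}
Let a solution be $K$-tame on $[\tau,t]$. Suppose that either $t-\tau=\frac14\mu^{-2}$, or $t-\tau\le\frac14\mu^{-2}$ and the solution is $K$-prepared at~$\tau$. Then at time~$t$,
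\[
\|U-\cV\psi\|_2\lesssim\mu,\qquad\|g\|_{4/3}\lesssim\ell^2\mu^{3/2},
\]
and $\psi$ satisfies the conditions of Definition~\ref{def:approx} with a constant that depends only on~$K$.
\end{proposition}

\begin{proof}
\emph{First bounds.}
Throughout $[\tau,t]$ we have
\[
\|\psi\|_2\lesssim1,\qquad\|\Lambda\psi\|_2\lesssim\mu,\qquad\|\psi\|_4+\|\psi\|_\infty\lesssim\mu^{1/2}.
\]
Write $U=\cV\psi+e$. By~\eqref{eq:split}, $e=e_1+h(D)\psi^2+g$, where $e_1=\Phi(D)\psi-\cV\psi$ has type~$-$. The symbol that defines $e_1$ is a smooth multiple of $\Lambda$ plus a smooth multiple of~$\eps^2$. So each of the three parts of $e$ has $\|\cdot\|_2$ norm $\lesssim\mu$, and $\|e\|_p\lesssim\mu$ for all $p\ge2$. Therefore
\[
B_1:=B(U,U)-B(\cV\psi,\cV\psi)=B(\cV\psi,e)+B(e,\cV\psi)+B(e,e)
\]
satisfies $\|B_1\|_{4/3}^-+\|B_1\|_2^-\lesssim\mu^{3/2}$. Since $B(\cV\psi,\cV\psi)$ has type~$+$, the order parameter obeys
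\begin{equation}\label{eq:psi}
\partial_t\psi=\lambda(D)\psi-\chi(D)\langle\Phi(D),B_1\rangle.
\end{equation}
Thus $\|\partial_t\psi\|_2\lesssim\mu$.

Apply Duhamel's formula to~\eqref{eq:psi} from time~$\tau$, and use~\eqref{eq:heat}. The initial term of $\Lambda^2\psi$ is $O(\mu^2)$ in the first case of the proposition. In the second it is $O(\mu^{3/2})$, by preparation. So
\begin{equation}\label{eq:L2psi}
\|\Lambda^2\psi(t)\|_2\lesssim\ell\mu^{3/2}.
\end{equation}

\emph{The fast remainder.}
Let $\mathcal J(v,w,\theta)=(0,\theta,w)$. By the definition of~$h$, we have $\partial_tV=\cL V+\PP Z$ with
\[
Z=b_*(D)(\psi\Lambda\psi)-B_1+(R-R_c)\mathcal Jh(D)\psi^2-2h(D)(\psi\,\partial_t\psi),
\]
where we used~\eqref{eq:source}. H\"older's inequality with exponents $4$ and $2$ gives $\|Z\|_{4/3}^-\lesssim\mu^{3/2}$. Now
\[
g(t)=S(t-\tau)V(\tau)+\int_\tau^tS(t-t')Z(t')\,dt'.
\]
In the first case the initial term is exponentially small, since $\|V\|_{4/3}^-\lesssim\mu^{-1/2}$. In the second it is bounded by preparation. Lemma~\ref{lem:fast} gives $\|g(t)\|_{4/3}\lesssim\ell^2\mu^{3/2}$.

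\emph{The slow equation.}
Expand $B_1$ in~\eqref{eq:psi}. The terms $B(\cV\psi,e_1)+B(e_1,\cV\psi)$ have type~$+$ and drop out. The terms $B(\cV\psi,g)+B(g,\cV\psi)+B(e,e)$ have $\|\cdot\|_1^-$ norm at most a constant times
\[
\|\psi\|_4\|g\|_{4/3}+\|e\|_2^2\lesssim\ell^2\mu^2,
\]
so they belong in~$F$. What remains is the bilinear multiplier with symbol $\chi(k)n(k,k')$, applied to $\psi$ and~$\psi^2$. Treat the four parts of~\eqref{eq:n} in turn.
\begin{itemize}
\item The part $M(q)$ gives $\chi(D)(\psi M(D)\psi^2)$. This differs from $\psi M(D)\psi^2$ by $\Lambda G_1$, where $G_1$ is band-limited and $\|G_1\|_2\lesssim\|\psi\|_\infty\|\psi\|_4^2\lesssim\mu^{3/2}$.
\item The part $\Lambda(k)n_1$ gives $\Lambda G_2$, with the same bound.
\item The part $\Lambda(k')n_2$ has $\|\cdot\|_1$ norm $\lesssim\|\Lambda\psi\|_2\|\psi\|_4^2\lesssim\mu^2$.
\item The part $\eps^2n_3$ has $\|\cdot\|_1$ norm $\lesssim\mu^3$.
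\end{itemize}
Lastly, \eqref{eq:disp} gives $\lambda(D)\psi=\eps^2\psi-d\Lambda^2\psi+\Lambda G_3$ with $G_3=a_1(D)\Lambda^2\psi+\eps^2a_2(D)\psi$. By~\eqref{eq:L2psi}, $\|G_3\|_2\lesssim\ell\mu^{3/2}$. This establishes~\eqref{eq:forced} for~$\psi$.
\end{proof}

\section{The model emerges}\label{sec:emerge}

We now prove Theorem~\ref{thm:main}. At each stage the fluid follows a solution of the model, and the dissipation of the model then allows the scale to be halved.

We use the standard local theory of~\eqref{eq:rb} on a periodic layer \citep[e.g.][]{Temam97}: divergence-free $H_0^1$ data give a unique solution that is continuous in~$H^1$, is smooth for $t>0$, and continues for as long as its $H^1$ norm is bounded. By~\eqref{eq:split}, tameness bounds this norm.

\subsection{Descend through the scales}

Define
\[
\mu_j:=\max\{2^{-j}\mu_0,\eps\},\qquad T_0:=0,\qquad T_{j+1}:=T_j+\mu_j^{-2}.
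\]
Call $[T_j,T_{j+1}]$ stage~$j$, and use the scale $\mu_j$ on it. The stages with $\mu_j>\eps$ last at most $\frac43\eps^{-2}$ in total. The hypothesis $\mu_0\le c(\log L)^{-18}$ makes $\ell^3\mu^{1/6}$ as small as we please at every scale, when $c$ is small.

Changing $\mu$ by a factor of at most two changes $\|\cdot\|_*$ and $\mu^{-1}\|\cdot\|_{4/3}$ by at most an absolute factor $C_1\ge1$. With the constants of Lemma~\ref{lem:diss}, fix
\[
K\ge C_1(K_0+1),\qquad K_1:=\bar K(K)+2.
\]

\paragraph{The initial data are prepared}
At scale $\mu=\mu_0$ the data satisfy $\|\psi(0)\|_*\lesssim\mu$ and $\|\Lambda^2\psi(0)\|_2\lesssim\mu^2$. The field $V(0)$ has $H^2$ norm $O(\mu^3)$ on each cell, vanishes on the plates, and has divergence-free velocity. So $\cL V(0)=\PP Z_0$ with $\|Z_0\|_{4/3}^-\lesssim\mu^{3/2}$. Also $\|g(0)\|_{4/3}\lesssim\mu^{3/2}$. The identity $S(t)V(0)=g(0)+\int_0^tS(t')Z_0\,dt'$ and Lemma~\ref{lem:fast} show that the solution is prepared at time zero, with a fixed constant.

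\paragraph{Induction}
We claim that $\|\psi(T_j)\|_*\le K$ at scale~$\mu_j$, and that the solution exists throughout stage~$j$ with
\begin{equation}\label{eq:boot}
\|\psi\|_*<K_1,\qquad\|g\|_{4/3}<\mu_j.
\end{equation}

Suppose the first assertion holds for~$j$, and the second for all earlier stages. If $j\ge1$, the preceding stage lasts at least $\frac14\mu_j^{-2}$ and is $C_1K_1$-tame at scale~$\mu_j$. Proposition~\ref{prop:reduce} then shows that \eqref{eq:boot} holds at~$T_j$. For $j=0$ this was shown above.

For as long as \eqref{eq:boot} continues to hold, Proposition~\ref{prop:reduce} applies at each time of the stage. It gives $\|g\|_{4/3}\lesssim\ell^2\mu_j^{3/2}$, so that $\|g\|_{4/3}\le\frac12\mu_j$. It also makes $\psi$ an approximate solution. Let $\phi$ solve~\eqref{eq:sh} with $\phi(T_j)=\psi(T_j)$. By Lemma~\ref{lem:diss} it too is an approximate solution, with $G=F=0$. Proposition~\ref{prop:stable} gives
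\[
\|\psi-\phi\|_*\lesssim\ell^3\mu_j^{1/6},\qquad\text{hence}\qquad\|\psi-\phi\|_*\le1.
\]
Thus $\|\psi\|_*\le\bar K(K)+1$. Both inequalities in~\eqref{eq:boot} have been strictly improved, so by continuity they hold on the whole stage. At its end $\|\psi\|_*\le K_0+1$. At the next scale this gives $\|\psi(T_{j+1})\|_*\le K$, which completes the induction and proves Part~1.

\paragraph{Size and accuracy}
For $t\ge2\eps^{-2}$ the scale is $\mu=\eps$, and $\rms U=\eps\|U\|_2$. Part~2 follows from $\|\psi\|_*\le K_1$, from~\eqref{eq:agmon}, and from $\|U-\cV\psi\|_2\lesssim\eps$.

For Part~3, both $\psi$ and $\phi$ are approximate solutions for all $t\ge t_0$, with a fixed constant. Their difference $r$ obeys~\eqref{eq:stable}. Also $\|\cV r\|_2\lesssim\|r\|_2+\|\Lambda r\|_2\lesssim\|r\|_2+\eps$. Adding the bound on $U-\cV\psi$ and multiplying by $\eps$ gives~\eqref{eq:error}.

\subsection{Every model solution is realised}

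To prove Part~4, take $\mu_0=\mu=\eps$ and $\delta=\eps^{1/2}$. Let $\sigma$ be a smooth compactly supported function on $\RR$ that equals one near zero. Put $\psi_0=\sigma(\Lambda/\delta)\phi(0)$ and $r_0=\phi(0)-\psi_0$. By \eqref{eq:mult} and~\eqref{eq:agmon},
\[
\|r_0\|_2\lesssim\eps^{1/2},\qquad\|\Lambda r_0\|_2\lesssim\eps,\qquad\|r_0\|_\infty\lesssim\eps^{3/4},\qquad\|\Lambda^2\psi_0\|_2\lesssim\eps^{3/2}.
\]
In particular $\|r_0\|_4^2\lesssim\eps^{5/4}$, so $\|\psi_0\|_*\lesssim1$.

Start the fluid from $U_0=\Phi(D)\psi_0+h(D)\psi_0^2$. As $\chi=1$ on the spectrum of~$\psi_0$, we have $\psi(0)=\psi_0$ and $S(t)V(0)=0$. So the solution is prepared, and $g(0)=0$. The induction above applies once its constant $K$ is enlarged to exceed $\|\psi_0\|_*$. Hence the solution is global, and $\psi$ is an approximate solution for all $t\ge0$. Now \eqref{eq:stable}, with $\|r(0)\|_2\lesssim\eps^{1/2}$, gives~\eqref{eq:error}. This completes the proof of Theorem~\ref{thm:main}.\qed

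\subsection{Application: patterns freeze in the mean}

The Boussinesq equations are not a gradient flow, but the model is. The fluid inherits the main consequence. Let $\avg$ denote the horizontal average.

\begin{corollary}\label{cor:freeze}
For the solutions in Parts~1--3 of Theorem~\ref{thm:main}, and for $0\le\tau\le\eps^{-2}$,
\[
\limsup_{T\to\infty}\frac1T\int_0^T\avg\int_I|U(t+\tau)-U(t)|^2\,dy\,dt\lesssim\eps^{13/6}\log^3(L/\eps).
\]
\end{corollary}

The natural size of the left-hand side is~$\eps^2$. The bound is $o(\eps^2)$ as $\eps\to0$ whenever $\log L=o(\eps^{-1/18})$. In such layers, convection near onset cannot keep rearranging its pattern on the time scale~$\eps^{-2}$.

\begin{proof}
Take $\mu=\eps$. The functional
\[
\cF(f):=\avg\big(\tfrac d2(\Lambda f)^2-\tfrac12\eps^2f^2+\tfrac14f^2M(D)f^2\big)
\]
satisfies $\frac d{dt}\cF(\phi)=-\avg\phi_t^2$ on solutions of~\eqref{eq:sh}. Since $\avg|f|\lesssim\eps^2\|f\|_1$, we have $|\cF(f)-\cF(\tilde f)|\lesssim\eps^4\|f-\tilde f\|_*$ on bounded sets of $\|\cdot\|_*$.

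Fix $t\ge2\eps^{-2}$, and let $\phi$ solve the model with $\phi(t)=\psi(t)$. Cauchy--Schwarz in time and Proposition~\ref{prop:stable} give
\begin{align*}
\avg|\phi(t+\tau)-\psi(t)|^2&\le\eps^{-2}\big[\cF(\psi(t))-\cF(\phi(t+\eps^{-2}))\big]\\
&\le\eps^{-2}\big[\cF(\psi(t))-\cF(\psi(t+\eps^{-2}))\big]+C\ell^3\eps^{13/6}.
\end{align*}
The last bracket has zero long-time average, as $\cF(\psi)$ is bounded. Replacing $\phi(t+\tau)$ by $\psi(t+\tau)$ adds $O(\ell^4\eps^3)$, by~\eqref{eq:stable}. Replacing $\cV\psi$ by $U$ adds $O(\eps^4)$. Both are $O(\ell^3\eps^{13/6})$.
\end{proof}

\section{Conclusion}

The nonlocal Swift--Hohenberg equation~\eqref{eq:sh}, with the explicit kernel~\eqref{eq:M}, is a valid model of Rayleigh--B\'enard convection near onset. It emerges from all small initial data, and it describes arbitrary patterns with a quantified error. The same argument gives global regularity of small three dimensional solutions in layers that are exponentially wide in a power of~$1/\eps$.

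The estimates use three structural facts. The cubic term is monotone on parallel rolls. Crossing rolls meet transversally in Fourier space. And the leading quadratic source drives no mean flow between rigid plates.

The theorem has limits. It treats periodic layers, not the infinite layer or sidewalls, because Lemma~\ref{lem:fast} loses powers of $\log L$. The error is measured in local mean square, and I do not claim that the exponents $3/2$ and $18$ are optimal. Systems without the up--down symmetry have resonant triads, and stress-free plates have a neutral mean flow. Each of these requires a different model.

\appendix

\section{The critical wavenumber is unique}\label{app:circle}

This appendix proves Lemma~\ref{lem:circle}. Take a layer of unit depth, let $s=|k|^2$, and let $\|\cdot\|$ be the norm of $L^2(I)$. Motions with $w=\theta=0$ decay. On the others, after rescaling $W$ by~$\sqrt\nu$, the form $-\langle U,\cL(k)U\rangle$ becomes
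\[
Q_s(Y)=s^{-1}\|W''\|^2+2\|W'\|^2+\|\Theta'\|^2+sP(Y)-2\sqrt{\Ra}\,\langle W,\Theta\rangle.
\]
Here $Y=(W,\Theta)\in H_0^2\times H_0^1$ and $P(Y)=\|W\|^2+\|\Theta\|^2$. Fix $\Ra$ at the largest value for which $Q_s\ge0$ for all $s>0$. The neutral value of $\Ra$ is continuous in~$s$ and tends to infinity as $s\to0$ or $s\to\infty$. So some $Q_{s_1}$ has a null vector $Y_1=(W_1,\Theta_1)\ne0$.

\paragraph{Locate the null vectors}
The classical trial profiles $(1-4y^2)^2$ and $1-4y^2$ give
\[
\Ra\le\tfrac{28}{27}(s^2+24s+504)(s+10)/s\quad\text{for all }s.
\]
Taking $s=10$ shows $\Ra<1751$. By Poincar\'e's inequality, any null vector of any $Q_s$ has $W\ne0$ and
\[
\frac{\|W''\|^2}{\|W\|^2}\le\Gamma(s):=\frac{1751s}{\pi^2+s}-2\pi^2s-s^2.
\]
We have $\Gamma''\le-2$, $585<\Gamma(10.5)<585.1$ and $|\Gamma'(10.5)|<1$. So $\Gamma<586$ everywhere. Also $\Gamma(16.5)<500$.

The eigenvalues of the clamped operator $\partial_y^4$ are the fourth powers of the positive roots of $\cos a\cosh a=1$, namely $a=4.730\ldots$, $7.853\ldots$, $10.995\ldots$ and so on. The first three exceed $500$, $3800$ and $14000$, and their eigenfunctions are even, odd and even. Since $Q_s$ splits by parity, every null vector is even and has $s<16.5$.

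\paragraph{Complete the square}
Write an even pair as $aY_1+Y$, where $Y=(W,\Theta)$ satisfies $\langle W'',W_1''\rangle=0$. The Rayleigh quotients $\|W\|^2/\|W''\|^2$ of two such orthogonal even functions sum to at most the sum of the two largest inverse eigenvalues in the even class. Hence
\[
\|W\|^2\le\Big(\frac1{500}+\frac1{14000}-\frac1{586}\Big)\|W''\|^2\le\frac{\|W''\|^2}{2700}.
\]
Since $(2700/16.5+2\pi^2)\pi^2>1751$, it follows that
\[
Q_s(Y)-sP(Y)\ge cP(Y)\quad\text{for }s\le16.5.
\]

The function $s\mapsto Q_s(Y_1)$ has its minimum at~$s_1$, so $\|W_1''\|^2=s_1^2P(Y_1)$. Also $Y_1$ is $Q_{s_1}$-orthogonal to everything. Expanding therefore gives the identity
\[
Q_s(aY_1+Y)=sP\big(a(1-s_1/s)Y_1+Y\big)+\big[Q_s(Y)-sP(Y)\big].
\]
This vanishes only if $Y=0$ and $a(s-s_1)=0$. So the critical wavenumber is unique, and the zero eigenvalue is simple.

For $s$ near $s_1$ the identity gives $Q_s\ge c(s-s_1)^2P$ on even pairs. The squared $L^2$ norm of the corresponding field is $\lesssim P+Q_s$. Hence $\lambda\le-c(s-s_1)^2$, so $d>0$. Rescaling lengths to make $s_1=1$ completes the proof.\qed

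\section{The mean flow costs only logarithms}\label{app:fast}

This appendix proves Lemma~\ref{lem:fast}.

\paragraph{Bound the symbol}
Let $k=\varrho e_1$ with $\varrho>0$. The admissible fields are
\[
J_\varrho(X,Z,H)=(iX',Z,\varrho X,H),\qquad X\in H_0^2(I),\quad Z,H\in H_0^1(I).
\]
In these coordinates the weak form of the resolvent equation for $\cL(k)$ has coefficients that are polynomial in~$\varrho$. It remains a self-adjoint coercive problem, up to a bounded perturbation, at $\varrho=0$. There $X$ and $H$ decouple and the spectrum is negative.

Include the weight $1+\varrho$ in the $H^1$ norm. By Poincar\'e's inequality, a complex shift of $\varrho$ by $\gamma$ changes $J_\varrho$, the mass form and the Dirichlet form by a relative amount $O(|\gamma|)$, uniformly in $\varrho\ge0$. A Neumann series therefore extends the resolvent holomorphically to a disc of fixed radius about each $\varrho\ge0$. For $\zeta$ at distance at least $c(1+|\zeta|)$ from the spectrum, the extension is $O((1+|\zeta|)^{-1})$ from $L^2$ to~$L^2$, and $O((1+|\zeta|)^{-1/2})$ from $L^2$ to~$H^1$.

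Near the critical circle write the symbol of $S(t)$ as $(1-\chi)e^{t\cL}\PP+\chi e^{t\cL}\PP(1-\Pi)$. By Lemma~\ref{lem:circle}, for small $\eps$ each term involves only spectrum below a fixed negative number. The same holds for $e^{t\cL}\PP$ at all other wavenumbers. Apply the usual contour integral for the semigroup, and Cauchy's estimates in~$\varrho$. A general $k$ is obtained by conjugating with a rotation. Thus for $k\ne0$ and $|\alpha|\le3$,
\[
\|\partial_k^\alpha S(t,k)\|_{L^2\to L^2}+t^{1/2}\|\partial_k^\alpha S(t,k)\|_{L^2\to H^1}\lesssim e^{-ct}\min\{|k|,1\}^{-|\alpha|}.
\]
On the mode $k=0$ of the torus, $S(t)$ acts as a Dirichlet heat semigroup on $v$ and~$\theta$, and obeys the same bounds with $\alpha=0$.

\paragraph{Sum the kernel}
A periodic field has no nonzero wavevector shorter than $2\pi/L$. So split $S(t)$ smoothly into a piece with $|k|\gtrsim1$, the $O(\ell)$ dyadic pieces with $1/L\lesssim|k|\sim2^{-j}\lesssim1$, and the zero mode. Consider the norm of each piece between two unit cells offset by $m\in\mathbb Z^2$. Apart from the time factors, these norms are bounded as follows.
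\begin{itemize}
\item For the first piece, by $(1+|m|)^{-3}$, as in the proof of~\eqref{eq:mult}.
\item For the $j$th dyadic piece, by $4^{-j}(1+2^{-j}|m|)^{-3}$, on integrating by parts.
\item For the zero mode, which averages over one period, by $L^{-2}$ if $|m|\lesssim L$, and by zero otherwise.
\end{itemize}
Each bound has sum $O(1)$ over~$m$. Hence there is an even sequence $\kappa_m$, with $\sum\kappa_m\lesssim\ell$, such that the cell-to-cell norms of $S(t)$ are at most $e^{-ct}\kappa_m$ from $L^2$ to~$L^2$, and $t^{-1/2}e^{-ct}\kappa_m$ from $L^2$ to~$H^1$.

\paragraph{Allow rough sources}
On a cell, $\|\cdot\|_{L^3}^2\lesssim\|\cdot\|_{L^2}\|\cdot\|_{H^1}$. This gives the bound $t^{-1/4}e^{-ct}\kappa_m$ from $L^2$ to~$L^3$. By self-adjointness the same bound holds from $L^{3/2}$ to~$L^2$.

Finally write $S(t)=S(t/2)\tilde S(t/2)$, where $\tilde S$ is defined with a narrower cut-off that is supported where $\chi=1$. Use the $L^{3/2}\to L^2$ bound for $\tilde S$ and the $L^2\to H^1$ bound for~$S$. The norms $\|\cdot\|_p$ are translation invariant, so Minkowski's inequality gives the factor $\ell^2t^{-3/4}e^{-ct}$.\qed

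\begin{thebibliography}{99}\raggedright
\bibitem[Belin \& Schneider(2026)]{BS26} Belin, T. \& Schneider, G. (2026), A Ginzburg--Landau approximation theorem for quasilinear pattern-forming systems in uniformly local Sobolev spaces, arXiv:2608.19035.
\bibitem[Chandrasekhar(1961)]{Chandra61} Chandrasekhar, S. (1961), \emph{Hydrodynamic and hydromagnetic stability}, Oxford University Press.
\bibitem[Collet \& Eckmann(1990)]{CE90} Collet, P. \& Eckmann, J.-P. (1990), The time dependent amplitude equation for the Swift--Hohenberg problem, \emph{Commun. Math. Phys.} 132, 139--153.
\bibitem[Cross(1980)]{Cross80} Cross, M. C. (1980), Derivation of the amplitude equation at the Rayleigh--B\'enard instability, \emph{Phys. Fluids} 23, 1727--1731.
\bibitem[Eckhaus(1993)]{Eckhaus93} Eckhaus, W. (1993), The Ginzburg--Landau manifold is an attractor, \emph{J. Nonlinear Sci.} 3, 329--348.
\bibitem[Fefferman(1970)]{Fefferman70} Fefferman, C. (1970), Inequalities for strongly singular convolution operators, \emph{Acta Math.} 124, 9--36.
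\bibitem[Kuehn \& Throm(2018)]{KT18} Kuehn, C. \& Throm, S. (2018), Validity of amplitude equations for non-local non-linearities, \emph{J. Math. Phys.} 59; arXiv:1706.03026.
\bibitem[Ma \& Spiegel(2011)]{MaSpiegel11} Ma, Y.-P. \& Spiegel, E. A. (2011), A diagrammatic derivation of (convective) pattern equations, \emph{Physica D} 240, 150--165.
\bibitem[Ma \& Wang(2006)]{MaWang06} Ma, T. \& Wang, S. (2006), Rayleigh--B\'enard convection: dynamics and structure in the physical space, arXiv:math/0611316.
\bibitem[Mielke \& Schneider(1995)]{MS95} Mielke, A. \& Schneider, G. (1995), Attractors for modulation equations on unbounded domains: existence and comparison, \emph{Nonlinearity} 8, 743--768.
\bibitem[Roberts(1992)]{Roberts92} Roberts, A. J. (1992), Planform evolution in convection: an embedded centre manifold, \emph{J. Austral. Math. Soc. B} 34, 174--198.
\bibitem[Roberts(1994)]{Roberts94} Roberts, A. J. (1994), The Swift--Hohenberg equation requires non-local modifications to model spatial pattern evolution of physical problems, arXiv:patt-sol/9412002.
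\bibitem[Roberts(2013)]{Roberts13} Roberts, A. J. (2013), Macroscale, slowly varying, models emerge from the microscale dynamics in long thin domains, arXiv preprint, October 2013.
\bibitem[Roberts \& Bunder(2017)]{RB17} Roberts, A. J. \& Bunder, J. E. (2017), Slowly varying, macroscale models emerge from microscale dynamics over multiscale domains, \emph{IMA J. Appl. Math.} 82, 971--1012.
\bibitem[Schl\"uter et al.(1965)]{SLB65} Schl\"uter, A., Lortz, D. \& Busse, F. (1965), On the stability of steady finite amplitude convection, \emph{J. Fluid Mech.} 23, 129--144.
\bibitem[Schneider(1994a)]{Schneider94a} Schneider, G. (1994a), Error estimates for the Ginzburg--Landau approximation, \emph{Z. Angew. Math. Phys.} 45, 433--457.
\bibitem[Schneider(1994b)]{Schneider94b} Schneider, G. (1994b), Global existence via Ginzburg--Landau formalism and pseudo-orbits of Ginzburg--Landau approximations, \emph{Commun. Math. Phys.} 164, 157--179.
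\bibitem[Schneider(1995)]{Schneider95} Schneider, G. (1995), Validity and limitation of the Newell--Whitehead equation, \emph{Math. Nachr.} 176, 249--263.
\bibitem[Schneider(1999)]{Schneider99} Schneider, G. (1999), Global existence results for pattern forming processes in infinite cylindrical domains: applications to 3D Navier--Stokes problems, \emph{J. Math. Pures Appl.} 78, 265--312.
\bibitem[Siggia \& Zippelius(1981)]{SZ81} Siggia, E. D. \& Zippelius, A. (1981), Pattern selection in Rayleigh--B\'enard convection near threshold, \emph{Phys. Rev. Lett.} 47, 835--838.
\bibitem[Swift \& Hohenberg(1977)]{SH77} Swift, J. \& Hohenberg, P. C. (1977), Hydrodynamic fluctuations at the convective instability, \emph{Phys. Rev. A} 15, 319--328.
\bibitem[Temam(1997)]{Temam97} Temam, R. (1997), \emph{Infinite-dimensional dynamical systems in mechanics and physics}, 2nd edn, Springer.
\bibitem[Yudovich(1966)]{Yudovich66} Yudovich, V. I. (1966), On the origin of convection, \emph{J. Appl. Math. Mech.} 30, 1193--1199.
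\end{thebibliography}

\end{document}
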